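\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\Hecke}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Zf}{\mathsf{Z}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\KZ}{\operatorname{KZ}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
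\numberwithin{equation}{section}
\title[Supports and Harish-Chandra series]{Supports in Cherednik categories $\mathcal{O}$ and modular Harish-Chandra series of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the Harish-Chandra series of the simple unipotent modules of a finite reductive group in characteristic $\ell$, assuming that the defining characteristic is good, that $\ell$ is very good, and that $\ell$ does not divide the order of the Weyl group. The series are given, label by label, by the cuspidal supports of simple modules in categories $\mathcal{O}$ of rational Cherednik algebras. In particular, cuspidal modules correspond to finite dimensional ones. For classical groups this yields a combinatorial answer in terms of two crystals on bipartitions.
\end{abstract}
\maketitle

\section{Introduction}
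Losev \cite{Lo} computed the supports of the simple modules in the categories $\OCat$ of cyclotomic rational Cherednik algebras. The support of a simple module records the smallest parabolic subgroup to which it has a nonzero restriction. The purpose of this paper is to show that these supports, and their analogs for other Weyl groups, solve an older problem: the distribution of the unipotent modular representations of a finite reductive group into Harish-Chandra series.

Let $\mathbf{G}$ be a connected reductive group over $\mathbb{F}_q$, let $G=\mathbf{G}(\mathbb{F}_q)$, and let $(W,S)$ be the Weyl group of the $BN$-pair of $G$. For $I\subset S$ we write $M_I$ for the standard Levi subgroup. Let $k$ be an algebraically closed field of characteristic $\ell$. Throughout the paper we assume:
\begin{itemize}
\item[(A)] $q$ is a power of a good prime for $\mathbf{G}$. The prime $\ell$ is odd, good for $\mathbf{G}$, and divides neither $q$ nor $|Z(\mathbf{G})/Z(\mathbf{G})^\circ|$.
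\end{itemize}
We write $d$ for the order of $q$ modulo $\ell$.

A simple $kG$-module is {\it cuspidal} if all its proper Harish-Chandra restrictions vanish. Any simple module is a quotient of a module induced from a cuspidal simple $kM_I$-module $D$. The pair $(I,D)$ is unique up to conjugation \cite{Hi} and is called the {\it cuspidal support}. The simple modules with a given cuspidal support form a {\it Harish-Chandra series}.

The unipotent characters of $G$ are labelled by triples $\rho=(J,\lambda,E)$. Here $\lambda$ is a cuspidal unipotent character of $M_J$, and $E$ is an irreducible representation of the relative Weyl group $W_\lambda$. The simple reflections of $W_\lambda$ are indexed by $S\setminus J$, and its Hecke algebra has parameters $q^{n_s}$ with $n_s\in\Z_{>0}$. By \cite{BDT}, the decomposition matrix of the unipotent blocks is unitriangular. So the same triples label the simple modules $D_\rho$ in these blocks. The problem is to find the cuspidal support of $D_\rho$.

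To $(J,\lambda)$ we attach the category $\OCat_c(W_\lambda)$ of the rational Cherednik algebra with parameter
\begin{equation}\label{eq:param}
c(s)=-n_s/d,
\end{equation}
in the conventions of \cite{Lo}. It has Verma modules $\Delta_c(E)$ and simple modules $L_c(E)$. The functors of Bezrukavnikov and Etingof \cite{BE} give each simple module a cuspidal support. The cuspidal objects here are the finite dimensional ones.

\subsection{Known results}
Geck, Hiss and Malle \cite{GHM} parametrized each series by the simple modules of a Hecke algebra. This does not tell which modules are cuspidal, or which labels belong to a given series. The answer is known for $\GL_n(q)$, see \cite{DD}, and for classical groups at linear primes \cite{GH}. For many groups of small rank it has been found together with the decomposition matrices, see \cite{DM} and the references there.

For the remaining primes, Gerber, Hiss and Jacon \cite{GHJ} conjectured that the {\it weak} series of unitary groups are governed by the crystal of a level two Fock space. Weak series only involve Levi subgroups whose linear factors are tori. Dudas, Varagnolo and Vasserot proved this in \cite{DVV1}, and treated the weak series in types $B$ and $C$ in \cite{DVV2}. For unitary groups they also used a Heisenberg action to relate cuspidal modules to finite dimensional modules over Cherednik algebras of type $B$. A close relation between unipotent blocks and categories $\OCat$ is expected in general, see \cite{DN} and the introduction of \cite{BR}. We are not aware of an earlier determination of the cuspidal unipotent modules for symplectic or orthogonal groups of arbitrary rank at non-linear primes, or of a result covering all types.

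On the Cherednik side, the supports for the groups $G(m,1,n)$ were counted in \cite{SV} and computed in \cite{Lo}, see also \cite{GN}. The simple modules of given support for exceptional Coxeter groups were counted in \cite{LSA}.

\subsection{Main results of this paper}
We identify the Grothendieck group of the unipotent blocks of $kG$ with $\bigoplus_{(J,\lambda)}K_0(\OCat_c(W_\lambda))$ by matching the reduction of $\rho=(J,\lambda,E)$ with $[\Delta_c(E)]$.

\begin{Thm}\label{Thm:main}
Assume that $\ell$ does not divide $|W|$. Let $\rho=(J,\lambda,E)$, and let $(I\setminus J, L_c(E'))$, where $J\subset I\subset S$, be the cuspidal support of $L_c(E)$.
\begin{enumerate}
\item The cuspidal support of $D_\rho$ is $(I,D_\sigma)$, where $\sigma$ is the unipotent character $(J,\lambda,E')$ of $M_I$. In particular, $D_\rho$ is cuspidal if and only if $L_c(E)$ is finite dimensional.
\item The classes of the cuspidal modules $D_\rho$ and the classes of the finite dimensional modules $L_c(E)$ span the same sublattice of the Grothendieck group.
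\end{enumerate}
\end{Thm}

So the Harish-Chandra series depend on $q$ and $\ell$ only through $d$. Some condition on $\ell$ is needed. For example, $\GL_{d\ell}(q)$ has a cuspidal unipotent module, while the Cherednik algebra of $\mathfrak{S}_{d\ell}$ with parameter $-1/d$ has no finite dimensional modules.

Now let $G$ be a unitary, symplectic or orthogonal group. Except for the principal series in split type $D$, the group $W_\lambda$ has type $B_m$, so $E$ is a bipartition $\mu$ of $m$. Set $a=2$ for unitary groups and $a=1$ otherwise, and let $e$ be the order of $q^a$ modulo $\ell$. The support of $L_c(\mu)$ is described by two integers $p_c(\mu),q_c(\mu)$: the stabilizer of its generic point is $B_{m-p_c(\mu)-eq_c(\mu)}\times\mathfrak{S}_e^{q_c(\mu)}$. For $e>1$ these integers are the depths of $\mu$ in an $\hat{\mathfrak{sl}}_e$-crystal and in an $\mathfrak{sl}_\infty$-crystal, and \cite[Section 5]{Lo} gives a combinatorial algorithm computing them.

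\begin{Cor}\label{Cor:classical}
In this situation, assume that $\ell$ does not divide $|W|$. Then the Levi subgroup in the cuspidal support of $D_{(J,\lambda,\mu)}$ has type
$$G'\times \GL_e(q^a)^{q_c(\mu)}\times\GL_1(q^a)^{p_c(\mu)},$$
where $G'$ is a classical group of the same kind as $G$.
\end{Cor}

The remaining series is covered by Theorem \ref{Thm:main} and the reduction from type $D$ to type $B$ in \cite[Section 6.2]{Lo}.

\subsection{Other results}
Part of the picture persists when $\ell$ divides $|W|$. Fix a square root of $q$ whose image $\bar v\in k$ has order $2d$.

\begin{Thm}\label{Thm:all}
Assume only (A), and let $\rho=(J,\lambda,E)$.
\begin{enumerate}
\item The cuspidal support of $D_\rho$ has the form $(I,D_{(J,\lambda,E')})$. The pair $(I\setminus J,E')$ is determined, up to conjugation, by $W_\lambda$, $(n_s)$, $E$ and $\bar v$.
\item The number $|I\setminus J|$ is at least the codimension of $\Supp L_c(E)$. In particular, if $L_c(E)$ is finite dimensional, then $D_\rho$ is cuspidal.
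\end{enumerate}
\end{Thm}

In types $B$ and $C$ we can classify the cuspidal modules for all odd $\ell$. We state this for even $d$, since odd $d$ is the linear case of \cite{GH}.

\begin{Thm}\label{Thm:BC}
Let $G=\operatorname{Sp}_{2n}(q)$ or $\operatorname{SO}_{2n+1}(q)$ with $q$ odd. Let $\ell\nmid q$ be any odd prime such that $d$ is even. Then $D_{(J,\lambda,\mu)}$ is cuspidal if and only if $p_c(\mu)=q_c(\mu)=0$.
\end{Thm}

We say nothing about bad defining characteristic, and we do not compute decomposition numbers.

\subsection{Idea of the proof}
We do not construct a functor between the two sides. On either side, the normalizer of a parabolic subgroup acts on the restriction functor by intertwining operators. We show that the span of the simple modules avoiding prescribed cuspidal supports is cut out by the eigenvalues of these operators. The eigenvalues are computed in the generic Hecke algebra and then specialized, to $e^{\pi\sqrt{-1}/d}$ for $\OCat$ and to $\bar v$ for $G$. On the Cherednik side it is enough to use operators whose eigenvalues are roots of unity of order prime to $\ell$, and these lose no information modulo $\ell$. So the spans agree, and unitriangularity recovers the labels from the spans.

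The comparison of eigenvalues follows an idea used to count simple modules of Hecke algebras, see \cite{GR} and \cite{GMi}. The reduction by cyclic shifts is modelled on \cite[Chapters 3 and 8]{GP}, and we carry it out with the gradient flow of He and Nie \cite{HN}.

\subsection{Content}
Section \ref{S_prelim} recalls the known results that we use. In Section \ref{S_crit} we prove the eigenvalue criterion in a setting that covers both sides. In Section \ref{S_tame} we sharpen it for categories $\OCat$. Section \ref{S_proofs} contains the proofs of the main results.

\section{Preliminaries}\label{S_prelim}
\subsection{Hecke algebras}\label{SS_Hecke}
In this subsection and the next, $(W,S)$ is any Weyl group with length function $l$, and $n_s$ are positive integers constant on the conjugacy classes of reflections. We write $w_I$ for the longest element of $W_I$, and set $r:=2|W|$.

Let $\Hecke$ be the Hecke algebra over $\Z[v^{\pm1}]$ with relations $(T_s-v^{n_s})(T_s+v^{-n_s})=0$, and let $\Hecke_I$ be its parabolic subalgebras. Over $\Q(v)$ the algebra $\Hecke$ is split semisimple, with simple modules $E_v$, $E\in\Irr(W)$. Let $\epsilon_E\in\Z$ be the scalar by which $\sum n_s s$ acts on $E$, the sum being over all reflections. The central element $T_{w_S}^2$ acts on $E_v$ by $v^{2\epsilon_E}$. See \cite[Chapter 9]{GP}.

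\subsubsection{Morphisms}
A {\it morphism} $u:I\to I'$ between subsets of $S$ is an element $u\in W$ that maps the simple roots of $I$ onto those of $I'$. Equivalently, $uIu^{-1}=I'$ and $l(us)>l(u)$ for $s\in I$. Then $T_uT_s=T_{usu^{-1}}T_u$ for $s\in I$. We write $N_I$ for the group of morphisms $I\to I$. Pairs consisting of a subset of $S$ and an object attached to it are {\it conjugate} if a morphism takes one to the other.

\subsubsection{Rational functions}\label{SSS_Z}
Let $w\in N_I$, and let $E'\in\Irr(W_I)$ be fixed by $w$. Choose $\varphi\in\GL(E'_v)$, defined over $\Q(v)$, such that
$$\varphi T_s=T_{wsw^{-1}}\varphi\quad (s\in I),\qquad \varphi^r=1.$$
This is possible for the following reason. The element $w$ acts trivially on the components of $I$ that are not simply laced, and the weights are constant on each orbit of the other components. So we can use Lusztig's isomorphism between the Hecke algebra and the group algebra, which commutes with diagram automorphisms \cite[Chapter 3]{Lu84}.

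For $E\in\Irr(W)$, define an operator $t_E$ on $\Hom_{\Hecke_I}(E'_v,E_v)$ by $t_E(g)=T_w\,g\,\varphi^{-1}$. Then $T_w$ acts on the $E'_v$-isotypic part of $E_v$ as $\varphi\otimes t_E$. Since $T_w$ is invertible in $\Hecke$, the eigenvalues of $t_E$ are units in the integral closure of $\Z[v^{\pm1}]$. In particular, $\det(X-t_E)\in\Z[v^{\pm1}][X]$. For a nonzero element $z$ of a field and $x\in\Z^{\Irr(W)}$, set
\begin{equation}\label{eq:Z}
\Zf_{I,w,E'}(x;z):=\prod_{E\in\Irr(W)}\left(\det(X-t_E)|_{v=z}\right)^{x_E}.
\end{equation}
This is a rational function in $X$.

\subsection{Categories $\OCat$}\label{SS_O}
Let $\h$ be the reflection representation of $W$, and let $c$ be as in (\ref{eq:param}). Set $\zeta:=e^{\pi\sqrt{-1}/d}$. The Euler element acts on the lowest weight space of $\Delta_c(E)$ by $\frac12\dim\h+\epsilon_E/d$. Hence
\begin{equation}\label{eq:triang_O}
[\Delta_c(E)]\in[L_c(E)]+\sum_{\epsilon_{E_1}>\epsilon_E}\Z[L_c(E_1)].
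\end{equation}
We also use the deformation $\OCat_R(W)$ over $R=\C[[\hbar]]$, with $c(s)=-n_s(1/d+\hbar)$. We make $R$ into a $\Z[v^{\pm1}]$-algebra by $v\mapsto\exp(\pi\sqrt{-1}(1/d+\hbar))$. The following facts hold over $R$ and over its residue field.

\begin{itemize}
\item[(O1)] The category $\OCat$ is a highest weight category with the Verma modules as standard objects. There is an exact functor $\KZ$ from $\OCat$ to $\Hecke$-modules that is fully faithful on projective objects. Over the fraction field of $R$ it is an equivalence sending $\Delta(E)$ to $E_v$. See \cite[Section 5]{GGOR} and \cite[Section 5.2]{Ro}.
\item[(O2)] There are exact functors $\Res_I:\OCat(W)\to\OCat(W_I)$ and $\Ind_I:\OCat(W_I)\to\OCat(W)$. They preserve projective objects, and $\Ind_I$ is left adjoint to $\Res_I$. The functor $\KZ$ intertwines them with restriction and induction for Hecke algebras. See \cite{BE} and \cite[Section 2]{Sh}. The same proofs work over $R$, compare \cite[Section 6.1]{RSVV}.
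\end{itemize}

Let $L\in\OCat_c(W)$ be simple, and let $I$ be minimal with $\Res_IL\ne0$. Then $\Supp L=W\h^{W_I}$, and the composition factors $L'$ of $\Res_IL$ are finite dimensional. The pair $(I,L')$ is unique up to conjugation, see \cite[Section 3]{BE} and \cite{LSA}. It is the cuspidal support of $L$.

\subsection{Finite reductive groups}\label{SS_G}
Now $(W,S)$ is again the Weyl group of $G$. Let $R$ be a sufficiently large complete discrete valuation ring of characteristic $0$ with residue field $k$ and fraction field $K$. We fix $\sqrt q\in R$ whose image $\bar v\in k$ has order $2d$. It exists because $\ell$ is odd.

Let $e_I\in RG$ be the averaging idempotent of the unipotent radical of the standard parabolic subgroup with Levi factor $M_I$. Harish-Chandra restriction is $V\mapsto e_IV$, and it preserves unipotent blocks. We write $\dot w$ for a representative of $w\in W$. For $w\in N_I$, the element $e_I\dot we_I$ is invertible in $e_IRGe_I$ by \cite{HL}.

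\subsubsection{Ordinary series}\label{SSS_ordinary}
Let $\lambda$ be a cuspidal unipotent character of $M_J$. The following is due to Lusztig, see \cite[Section 5]{Lu76}, \cite[Section 3]{Lu78} and \cite[Section 3.2]{GM}.

\begin{itemize}
\item[(G1)] Every morphism with source $J$ has target $J$ and fixes $\lambda$. The group $W_\lambda:=N_J$ is a Weyl group with simple reflections $\tilde s=w_{J\cup\{s\}}w_J$, $s\in S\setminus J$. For $x\in W_\lambda$, the element $x\tilde s$ is longer than $x$ in $W_\lambda$ if and only if $l(xs)>l(x)$.
\item[(G2)] For a $KG$-module $V$, the space $\Hom_{M_J}(\lambda,e_JV)$ is a module over the Hecke algebra of $W_\lambda$ with certain weights $n_s$, specialized at $v=\sqrt q$. Up to a scalar independent of $V$, the element $T_x$ acts by $g\mapsto e_J\dot xe_J\circ g\circ\phi_x^{-1}$, where $\phi_x$ intertwines $\lambda$ with its $\dot x$-conjugate. This identifies the series of $(J,\lambda)$ with $\Irr(W_\lambda)$. The same holds for $M_I$ with $I\supset J$, using the parabolic subalgebra given by $I\setminus J$.
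\end{itemize}

This is the labelling $(J,\lambda,E)$ used in the introduction. It follows from (G1) that, for $I\supset J$, the morphisms $I\to I'$ in $W$ are the same as the morphisms $I\setminus J\to I'\setminus J$ in $W_\lambda$. Here we use that $W_{J\cup\{s\}}$ is the smallest parabolic subgroup containing $W_J$ and $\tilde s$.

For a unipotent character $\rho$ of any $M_I$, let $\alpha(\rho)$ be the sum of the valuation and the degree of its degree polynomial. Within one series, the degree is inversely proportional to the Schur element. The valuation and the degree in $q$ of the Schur element of $E$ add up to $\epsilon_E$. So
\begin{equation}\label{eq:alpha}
\alpha(J,\lambda,E)=-\epsilon_E+(\text{a constant depending only on }I,J,\lambda).
\end{equation}

\subsubsection{Unitriangularity}
By the main theorem of Brunat, Dudas and Taylor \cite{BDT}, under (A) the decomposition matrix of the unipotent blocks is unitriangular with respect to the natural partial order on families. The function $\alpha$ is strictly monotone for this order, and (A) passes to Levi subgroups. So we have the following.

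\begin{itemize}
\item[(G3)] The simple modules in the unipotent blocks of $kM_I$ have a unique labelling $D_\sigma$ by unipotent characters such that the reduction of $\sigma$ lies in $[D_\sigma]+\sum_{\alpha(\sigma_1)<\alpha(\sigma)}\Z[D_{\sigma_1}]$.
\end{itemize}

\section{An eigenvalue criterion}\label{S_crit}
\subsection{Harish-Chandra data}
Let $(W,S)$ be a finite Coxeter system. Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. We replace $R$ by a finite extension whenever we need eigenvalues or roots.

\begin{defi}\label{defi:datum}
A {\it Harish-Chandra datum} consists of the following, for all $I\subset S$.
\begin{itemize}
\item An $R$-algebra $B_I$, free of finite rank over $R$. We write $B=B_S$.
\item A finite set $\Lambda_I$ with a function $\alpha:\Lambda_I\to\Z$, and $B_I$-lattices $\Delta_\sigma$, $\sigma\in\Lambda_I$. Morphisms $I\to I'$ act by bijections $\Lambda_I\to\Lambda_{I'}$ preserving $\alpha$. We write $\Lambda=\Lambda_S$.
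\item A projective $B$-module $Q_I$ and a homomorphism $B_I\to\E_I:=\End_B(Q_I)^{opp}$. We set $\Res_IV:=\Hom_B(Q_I,V)$.
\item For $w\in N_I$, an automorphism $w$ of $B_I$ and a unit $\T_w\in\E_I$ with $\T_wb=w(b)\T_w$.
\end{itemize}
We require three axioms.
\begin{itemize}
\item[(H1)] The modules $K\Delta_\sigma$ are absolutely simple and pairwise non-isomorphic, and the automorphisms $w$ permute them according to the action on $\Lambda_I$. The simple $kB_I$-modules are labelled as $D_\sigma$, $\sigma\in\Lambda_I$, so that $[k\Delta_\sigma]\in[D_\sigma]+\sum_{\alpha(\sigma_1)<\alpha(\sigma)}\Z[D_{\sigma_1}]$.
\item[(H2)] For $\rho\in\Lambda$, the $KB_I$-module $K\Res_I\Delta_\rho$ is a direct sum of modules $K\Delta_\sigma$. Each $\sigma\in\Lambda_I$ occurs for some $\rho$.
\item[(H3)] We have $k\E_I=\sum_{w\in N_I}\T_w\,kB_I+\E_I^0$. Here $\E_I^0$ is the set of elements acting by zero on $\Res_IV$ for every $kB$-module $V$ such that $\Res_{I'}V=0$ whenever $|I'|<|I|$.
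\end{itemize}
\end{defi}

We identify $K_0(kB\operatorname{-mod})$ with $\Z^\Lambda$ using the basis $[k\Delta_\rho]$. Let $f_\sigma\in B_I$ be a primitive idempotent with $f_\sigma D_\sigma\neq0$. For $y\in k\E_I$ and $x\in\Z^\Lambda$, the trace $\tr(y|\Res_Ix)\in k$ is defined by additivity.

A {\it test set} is a conjugation stable set $\X$ of pairs $(I,\sigma)$, $\sigma\in\Lambda_I$, with the following property. If $(I,\sigma)\in\X$, then $\X$ contains all $(I',\sigma')$ with $|I'|<|I|$, and all $(I,\sigma')$ with $\alpha(\sigma')>\alpha(\sigma)$. We set
$$U(\X):=\operatorname{Span}_\Z\{[D_\rho]\ :\ f_\sigma\Res_ID_\rho=0\text{ for all }(I,\sigma)\in\X\}.$$
This is a direct summand of $\Z^\Lambda$.

\subsection{The criterion}
\subsubsection{Eigenvalues}\label{SSS_eigen}
Fix $I$ and $w\in N_I$. Let $\tilde B=B_I[\T^{\pm1}]$ be the skew Laurent ring with $\T b=w(b)\T$. It acts on $\Res_IV$, with $\T$ acting as $\T_w$.

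Let $\Omega\subset\Lambda_I$ be a $w$-orbit, of length $m$. By Clifford theory and (H2), some $K\Res_I\Delta_\rho$ has a $\tilde B$-composition factor whose restriction to $B_I$ is $\bigoplus_{\sigma\in\Omega}K\Delta_\sigma$. Fix one and call it $\Delta(\Omega,1)$. It contains a $\tilde B$-lattice. For $a\in K^\times$, let $\Delta(\Omega,a)$ be obtained from it by multiplying $\T$ by an $m$th root of $a$. Every composition factor of every $K\Res_I\Delta_\rho$ is isomorphic to a unique $\Delta(\Omega,a)$. Here $a\in R^\times$, because $\T_w$ is an automorphism of the lattice $\Res_I\Delta_\rho$.

For $a\in R^\times$, the class of the reduction of $\Delta(\Omega,a)$ in $K_0(k\tilde B\operatorname{-mod})$ depends only on $\Omega$ and on the image $\bar a\in k^\times$. Denote it by $[\Omega,\bar a]$. By (H1),
\begin{equation}\label{eq:twisted_triang}
[\Omega,\bar a]=[D(\Omega,\bar a)]+(\text{classes of simples involving only smaller values of }\alpha).
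\end{equation}
Here $D(\Omega,\bar a)$ is a simple module restricting to $\bigoplus_{\sigma\in\Omega}D_\sigma$, and these modules are pairwise non-isomorphic. For $x\in\Z^\Lambda$, define $\nu(x;\Omega,\bar a)\in\Z$ as the sum of $x_\rho[K\Res_I\Delta_\rho:\Delta(\Omega,a)]$ over all $\rho$ and all lifts $a$ of $\bar a$. Then
\begin{equation}\label{eq:class}
[\Res_Ix]=\sum_{\Omega,\bar a}\nu(x;\Omega,\bar a)\,[\Omega,\bar a]\quad\text{in }K_0(k\tilde B\operatorname{-mod}).
\end{equation}
If $w$ fixes $\sigma$, we set
$$\nu_{I,w,\sigma}(x):=\sum_{\bar a}\nu(x;\{\sigma\},\bar a)\,[\bar a]\in\Z[k^\times].$$
Concretely, $\T_w$ acts on the $K\Delta_\sigma$-isotypic part of $K\Res_I\Delta_\rho$ as $\varphi'\otimes t'_\rho$, where $\varphi'$ is the action of $\T$ on $\Delta(\{\sigma\},1)$. Then $\nu_{I,w,\sigma}(\rho)$ is the multiset of the reductions of the eigenvalues of $t'_\rho$.

\subsubsection{Two lemmas}
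\begin{Lem}\label{Lem:eigen_to_trace}
Let $\X$ be a test set, and let $w\in N_I$. Suppose that $\nu_{I,w,\sigma}(x)=0$ for all $w$-fixed $\sigma$ with $(I,\sigma)\in\X$. Then $\tr(\T_wbf_\tau|\Res_Ix)=0$ for all $b\in B_I$ and $(I,\tau)\in\X$.
\end{Lem}
\begin{proof}
The trace of $\T bf_\tau$ on $\Delta(\Omega,a)$ is zero unless $\Omega$ is a single element $\sigma$ with $f_\tau\Delta_\sigma\neq0$. In that case $(I,\sigma)\in\X$ by (H1), and the trace is $a$ times an element of $R$ independent of $a$. Now apply (\ref{eq:class}).
\end{proof}

\begin{Lem}\label{Lem:indep}
Let $x=\sum_Vy_V[V]$, where $V$ runs over the simple $kB$-modules. Suppose that $\Res_{I'}V=0$ whenever $y_V\ne0$ and $|I'|<|I|$. Let $\tau\in\Lambda_I$, and suppose that $\tr(\T_wbf_\tau|\Res_Ix)=0$ for all $w\in N_I$ and $b\in B_I$. Then the image of $y_V$ in $k$ is zero for every $V$ with $f_\tau\Res_IV\neq0$.
\end{Lem}
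\begin{proof}
We have $f_\tau\Res_IV=\Hom_B(Q_If_\tau,V)$, and $Q_If_\tau$ is projective. So those spaces $f_\tau\Res_IV$ that are nonzero are pairwise non-isomorphic simple modules over $f_\tau k\E_If_\tau$. Their characters are linearly independent over $k$. By (H3) and our assumptions, the combination of these characters with coefficients $y_V$ is zero.
\end{proof}

\subsubsection{Statement and proof}
\begin{Prop}\label{Prop:crit}
Let $\X$ be a test set, and let $x\in\Z^\Lambda$. Then $x\in U(\X)$ if and only if $\nu_{I,w,\sigma}(x)=0$ for all $(I,\sigma)\in\X$ and all $w\in N_I$ fixing $\sigma$.
\end{Prop}
\begin{proof}
Let $\mathcal{N}\subset\Z^\Lambda$ be the common kernel of these maps. It is a saturated subgroup.

Let $x\in U(\X)$, and fix $I,w$. Then no $D(\Omega,\bar a)$ with $\{I\}\times\Omega\subset\X$ occurs in $[\Res_Ix]$. Suppose that $\nu(x;\Omega,\bar a)\neq0$ for some such $\Omega$, and choose one with the largest value of $\alpha$. All orbits with a larger value of $\alpha$ also lie in $\X$, so their coefficients vanish. By (\ref{eq:twisted_triang}) and (\ref{eq:class}), $D(\Omega,\bar a)$ occurs in $[\Res_Ix]$, a contradiction. So $U(\X)\subset\mathcal{N}$.

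Conversely, let $x=\sum y_V[V]\in\mathcal{N}$. Subtract the terms that lie in $U(\X)$. If $k$ has characteristic $\ell>0$ and all remaining $y_V$ are divisible by $\ell$, divide by $\ell$ and repeat. This keeps $x$ in $\mathcal{N}$. So if $\mathcal{N}\ne U(\X)$, we can find $x\in\mathcal{N}$ and a simple $V\notin U(\X)$ whose coefficient has nonzero image in $k$.

Let $x'$ be obtained from $x$ by dropping the terms whose coefficients vanish in $k$. The $k$-valued traces on $\Res_Ix$ and $\Res_Ix'$ agree. Choose $(I,\tau)\in\X$ with $|I|$ minimal such that $f_\tau\Res_IV\ne0$ for some $V$ occurring in $x'$. Since $\X$ is a test set, all $V$ occurring in $x'$ are killed by $\Res_{I'}$ for $|I'|<|I|$. By Lemma \ref{Lem:eigen_to_trace}, Lemma \ref{Lem:indep} applies to $x'$ and gives a contradiction.
\end{proof}

\subsection{The two examples}
\subsubsection{Finite reductive groups}\label{SSS_datum_G}
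Let $B_I$ be the sum of the unipotent blocks of $RM_I$. Let $\Lambda_I$ be the set of unipotent characters of $M_I$, with the function $\alpha$ from \ref{SSS_ordinary}, and let $\Delta_\sigma$ be any lattice affording $\sigma$. Set $Q_I=Be_I$ and $\T_w=e_I\dot we_I$.

Axiom (H1) is (G3), and (H2) is clear. The algebra $\E_I$ is spanned by the elements $g_1e_I\dot xe_Ig_2$, where $g_1,g_2\in M_I$ and $x$ is of minimal length in $W_IxW_I$. We have $e_I\dot xe_I=e_I\dot xe_{I'}$ with $I'=I\cap x^{-1}Ix$, and $I'=I$ if and only if $x\in N_I$. This gives (H3).

\subsubsection{Categories $\OCat$}\label{SSS_datum_O}
We use the setting of Section \ref{SS_O}. Let $P_I$ be the direct sum of the indecomposable projectives of $\OCat_R(W_I)$. Set
$$B_I=\End(P_I)^{opp},\qquad Y_I=\KZ(P_I),\qquad Q_I=\Ind_IP_I,$$
and identify $\OCat_R(W_I)$ with $B_I\operatorname{-mod}$. We take $\Lambda_I=\Irr(W_I)$, the Verma modules for $\Delta_\sigma$, and $\alpha=-\epsilon$. Then (H1) and (H2) follow from (\ref{eq:triang_O}), (O1) and (O2). Also, $\Hom(Q_I,\bullet)$ is the functor $\Res_I$ of (O2), and
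$$\Hom(Q_{I'},Q_I)=\Hom_\Hecke(\Hecke\otimes_{\Hecke_{I'}}Y_{I'},\Hecke\otimes_{\Hecke_I}Y_I).$$

A morphism $u:I\to I'$ identifies the Cherednik algebras of $W_I$ and $W_{I'}$. So there is a bijection $\phi_u:Y_I\to Y_{I'}$ that matches the indecomposable summands and satisfies $\phi_uT_s=T_{usu^{-1}}\phi_u$ for $s\in I$. The formula
\begin{equation}\label{eq:Tu}
h\otimes y\mapsto hT_u\otimes\phi_u^{-1}(y)
\end{equation}
defines an isomorphism $Q_{I'}\to Q_I$. Precomposition with it is an isomorphism of functors $\T_u:\Res_I\to\Res_{I'}$. We have $\T_uB_I=B_{I'}\T_u$. If $f_\sigma$ is the projection to a summand of $P_I$, then $\T_uf_\sigma=f_{u\sigma}\T_u$. For $w\in N_I$ this defines $\T_w$ and the automorphism $w$ of $B_I$.

It remains to check (H3). This is a form of the Mackey formula, compare \cite{LSA}. We work over the residue field $\C$. We have
\begin{equation}\label{eq:Mackey}
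\C\E_I=\bigoplus_x\Hom_{\Hecke_I}(Y_I,\ \Hecke_IT_x\Hecke_I\otimes_{\Hecke_I}Y_I),
\end{equation}
where $x$ runs over the minimal double coset representatives. For $x\in N_I$ the summand is $\T_x\C B_I$.

For any other $x$, set $I'=I\cap xIx^{-1}\subsetneq I$. The module $\Hecke_IT_x\Hecke_I\otimes_{\Hecke_I}Y_I$ is induced from an $\Hecke_{I'}$-module $Y'$, which is a restriction of $Y_I$ transported by $x$. By (O2), $Y'=\KZ(P')$ for a projective object $P'\in\OCat_c(W_{I'})$. By (O1), every endomorphism of $Q_I$ in this summand factors through $\Ind_{I'}P'$. Since $\Hom(\Ind_{I'}P',V)=\Hom(P',\Res_{I'}V)$, the summand lies in $\E_I^0$.

\subsubsection{Comparison with the generic Hecke algebra}
For $x\in\Z^\Lambda$ in the setting of \ref{SSS_datum_G}, let $x^\lambda\in\Z^{\Irr(W_\lambda)}$ be its component in the series of $(J,\lambda)$.

\begin{Lem}\label{Lem:generic}
\begin{enumerate}
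\item In the setting of \ref{SSS_datum_O}, $\nu_{I,w,E'}(x)=0$ if and only if $\Zf_{I,w,E'}(x;\zeta)=1$.
\item In the setting of \ref{SSS_datum_G}, let $\sigma=(J,\lambda,E')$. Then $\nu_{I,w,\sigma}(x)=0$ if and only if $\Zf_{I\setminus J,w,E'}(x^\lambda;\bar v)=1$, where $\Zf$ is formed in $W_\lambda$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) By (O1) and (O2), $K\Res_I\Delta_E=\Hom_{\Hecke_I}(Y_I,E_v)$ after extending scalars to $K$. By (\ref{eq:Tu}), $\T_w$ acts on this space by $g\mapsto T_wg\phi_w^{-1}$. So the multiplicity space of $K\Delta_{E'}$ is $\Hom_{\Hecke_I}(E'_v,E_v)$, and $t'_E=\gamma t_E$ for a scalar $\gamma$ independent of $E$. Both $t'_E$ and $t_E$ have unit eigenvalues, and the multiplicity space is nonzero for some $E$. So $\gamma\in R^\times$. Thus, up to translation by $\bar\gamma$, the element $\nu_{I,w,E'}(x)$ is the divisor of $\Zf_{I,w,E'}(x;\zeta)$.

(2) Only characters $\rho=(J,\lambda,E)$ contribute to $\nu_{I,w,\sigma}$. Let $V$ afford such a character. By (G2), the multiplicity space of $\sigma$ in $e_IV$ is the specialization of $\Hom_{\Hecke_{I\setminus J}}(E'_v,E_v)$ at $v=\sqrt q$.

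Write $e_J=e'e_I$, where $e'$ is the corresponding idempotent for $M_J\subset M_I$. Since $w\in N_I\subset N_J$, the element $e_I\dot we_I$ commutes with $e'$ and restricts to $e_J\dot we_J$ on $e_JV$. Apply $\Hom_{M_J}(\lambda,e'\bullet)$ to the $\sigma$-isotypic part of $e_IV$. By (G2), $T_w$ acts on the result as $\varphi''\otimes t'_\rho$, where $\varphi''$ is an operator on the specialization of $E'_v$ that is independent of $\rho$. It satisfies the same intertwining relation as $\varphi$, so it is proportional to the specialization of $\varphi$. Hence $t'_\rho=\gamma\,t_E|_{v=\sqrt q}$ with $\gamma$ independent of $\rho$. We conclude as in (1).
\end{proof}

\section{Tame elements}\label{S_tame}
In this section $(W,S)$ is as in Section \ref{SS_Hecke}. We call $w\in W$ {\it tame} if, for every $E$, the eigenvalues of $T_w^r$ on $E_v$ are integer powers of $v$. Our goal is to show that for categories $\OCat$ only tame elements are needed in Proposition \ref{Prop:crit}.

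Let $\h_{\mathbb{R}}$ be the real reflection representation. Let $C\subset\h_{\mathbb{R}}$ be the fundamental chamber, and let $C_I$ be its face spanning the fixed space $\h^I_{\mathbb{R}}$ of $W_I$.

\subsection{A sufficient condition}
Let $w\in N_I$. Write $\h^I_{\mathbb{R}}=V_1\oplus\dots\oplus V_m$, where $w+w^{-1}$ acts on $V_j$ by $2\cos\theta_j$ and $0\leqslant\theta_1<\dots<\theta_m\leqslant\pi$. We call $\xi=\sum\xi_j$, $\xi_j\in V_j$, {\it generic} if every root vanishing on $\xi_j$ vanishes on $V_j$. The next lemma is a variant of the construction of good elements in \cite{GMi} and \cite{HN}.

\begin{Lem}\label{Lem:tame}
Suppose that there is a generic $\xi$ such that, for each positive root $\beta$ that is nonzero on $\h^I_{\mathbb{R}}$, the first nonzero number among $\beta(\xi_1),\dots,\beta(\xi_m)$ is positive. Then $w$ is tame.
\end{Lem}
\begin{proof}
Choose $z_j\in V_j\otimes\C$ with $\operatorname{Re}z_j=\xi_j$ and $wz_j=e^{\sqrt{-1}\theta_j}z_j$. Let $z_{m+1}=\xi_{m+1}$ be the sum of the positive coroots of $W_I$, and set $\theta_{m+1}=0$. Note that $w$ fixes $z_{m+1}$.

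For a positive root $\beta$, let $j(\beta)$ be the first index with $\beta(\xi_j)\ne0$. Then $\operatorname{Re}\beta(z_{j(\beta)})>0$. By genericity, $\beta(z_j)=0$ for $j<j(\beta)$. So for small $\delta>0$ the map
$$\Phi:(S^1)^{m+1}\to\h,\qquad (u_j)\mapsto\sum_j\delta^ju_jz_j,$$
has image in the complement $\h^{reg}$ of the reflection hyperplanes.

Set $p(s)=\Phi\big((e^{\sqrt{-1}s\theta_j})_j\big)$. Then $\operatorname{Re}p(0)\in C$ and $p(s+1)=wp(s)$. For $s\in[0,1]$ and every positive root $\beta$, the argument of $\beta(p(s))$ lies in $(-\pi/2,3\pi/2)$. The subset of $\h^{reg}$ defined by these conditions on arguments is star-shaped with respect to any point of $\sqrt{-1}\,C$. So $p|_{[0,1]}$ is homotopic to the path from $C$ to $wC$ through $\sqrt{-1}\,C$. This path represents the positive lift of $w$ to the braid group $\pi_1(\h^{reg}/W)$. (With the opposite convention it represents the lift of $w^{-1}$. This does not matter, as $T_w$ and $T_{w^{-1}}$ have the same eigenvalues.)

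Hence the loop $p|_{[0,r]}$ represents $T_w^r$. It comes from the fundamental group of the torus $(S^1)^{m+1}$. This abelian group is generated by the loops $\gamma_j$ along which $u_j=\dots=u_{m+1}$ runs once around the circle, while $u_1=\dots=u_{j-1}=1$.

Since $\delta$ is small, $\Phi(\gamma_j)$ is the full twist of the parabolic subgroup fixing $z_1,\dots,z_{j-1}$. So it is conjugate to some $T_{w_{I'}}^2$. The eigenvalues of $T_{w_{I'}}^2$ on $E_v$ are of the form $v^{2\epsilon_{E'}}$ with $E'\in\Irr(W_{I'})$. Thus $T_w^r$ is a product of commuting elements whose eigenvalues are powers of $v$.
\end{proof}

\subsection{Cyclic shifts}
Let $w\in N_I$ and $w'\in N_{I'}$. We say that $(I',w')$ is a {\it cyclic shift} of $(I,w)$ if there are morphisms $y_2:I\to I'$ and $y_1:I'\to I$ with
$$w=y_1y_2,\qquad l(w)=l(y_1)+l(y_2),\qquad w'=y_2y_1.$$
Note that $l(w')\leqslant l(w)$.

\begin{Lem}\label{Lem:shift}
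Every pair $(I,w)$ can be transformed by a sequence of cyclic shifts into a pair $(I',w')$ with $w'$ tame.
\end{Lem}
\begin{proof}
Consider the arrangement cut out in $\h^I_{\mathbb{R}}$ by the reflection hyperplanes not containing it. Each of its chambers has the form $A=x^{-1}C_{I'}$ for a unique morphism $x:I\to I'$. Set $w_A:=xwx^{-1}\in N_{I'}$.

Let $\operatorname{dist}(A,A')$ be the number of reflection hyperplanes separating two chambers. If $A,A'$ correspond to $x,x'$, then $l(x'x^{-1})=\operatorname{dist}(A,A')$. In particular, $l(w_A)=\operatorname{dist}(A,wA)$.

Let $A,A'$ be adjacent, and set $u=x'x^{-1}$. Suppose that their common wall separates $A$ from $wA$. Then $\operatorname{dist}(A,wA)=\operatorname{dist}(A,A')+\operatorname{dist}(A',wA)$. So the lengths add in $w_A=u^{-1}\cdot(x'wx^{-1})$. Similarly, if the wall separates $A$ from $w^{-1}A$, then the lengths add in $w_A=(xwx'^{-1})\cdot u$. In both cases $w_{A'}$ is a cyclic shift of $w_A$.

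Following \cite{HN}, consider the flow $\xi(s)=\exp(s(w+w^{-1}))\xi$, $s\geqslant0$, starting at a generic $\xi\in C_I$. For a root $\beta$ we have
$$\tfrac{d}{ds}\beta(\xi(s))=\beta(w\xi(s))+\beta(w^{-1}\xi(s)).$$
If the linear function $\beta\circ(w+w^{-1})$ vanishes on the wall $\ker\beta$, then this wall is invariant under the flow and is never met. Otherwise the function vanishes on a subspace of codimension one in the wall. So for almost all $\xi$ the trajectory meets the walls one at a time and transversally. It does so finitely many times, since $\beta(\xi(s))$ is a real exponential sum.

Suppose that the trajectory passes from $A$ to $A'$ at a point $\eta$. Choose a root $\beta$ defining the wall, with $\beta>0$ on $A'$. Then $\beta(w\eta)+\beta(w^{-1}\eta)>0$. Hence $\beta$ is positive on $wA$ or on $w^{-1}A$, while it is negative on $A$. So $w_{A'}$ is a cyclic shift of $w_A$.

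For $s\gg0$ the trajectory stays in one chamber $A=x^{-1}C_{I'}$. The sign of a root $\beta$ on $A$ is the sign of the first nonzero number among $\beta(\xi_1),\dots,\beta(\xi_m)$. So Lemma \ref{Lem:tame} applies to $w_A$ and $x\xi$.
\end{proof}

\subsection{The criterion for categories $\OCat$}
\begin{Prop}\label{Prop:crit_tame}
Let $\X$ be a test set for the datum of \ref{SSS_datum_O}. Suppose that $\nu_{I,w,\sigma}(x)=0$ for all $(I,\sigma)\in\X$ and all tame $w\in N_I$ fixing $\sigma$. Then $x\in U(\X)$.
\end{Prop}
\begin{proof}
Suppose not. Choose $(I_0,\tau)\in\X$ with $|I_0|$ minimal such that $f_\tau\Res_{I_0}V\neq0$ for some simple $V$ occurring in $x$. Then all simples occurring in $x$ are killed by $\Res_{I'}$ for $|I'|<|I_0|$.

For $I$ conjugate to $I_0$, let $f_I$ be the sum of the $f_\sigma$ with $(I,\sigma)\in\X$. Since $\X$ is conjugation stable, $\T_uf_I=f_{I'}\T_u$ for every morphism $u:I\to I'$. We claim that
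\begin{equation}\label{eq:vanish}
\tr(\T_wbf_I|\Res_Ix)=0\quad\text{for all }b\in B_I
\end{equation}
for all such $I$ and all $w\in N_I$. Replacing $b$ by $bf_\tau$ and using Lemma \ref{Lem:indep}, we then get a contradiction, since the residue field has characteristic $0$.

We prove the claim by induction on $l(w)$. For tame $w$ it holds by Lemma \ref{Lem:eigen_to_trace}. By Lemma \ref{Lem:shift}, it remains to show that (\ref{eq:vanish}) holds for $(I,w)$ provided it holds for a cyclic shift $(I',w')$ and for all elements shorter than $w$.

Write $w=y_1y_2$ and $w'=y_2y_1$ as in the definition. Since the lengths add, (\ref{eq:Tu}) gives $\T_wB_I=\T_{y_1}\T_{y_2}B_I$. By cyclicity of the trace, each trace in (\ref{eq:vanish}) equals
$$\tr(\T_{y_2}\T_{y_1}b'f_{I'}|\Res_{I'}x)$$
for some $b'\in B_{I'}$. By (\ref{eq:Tu}) again, $\T_{y_2}\T_{y_1}$ is given by right multiplication by $T_{y_2}T_{y_1}\in\Hecke$, tensored with a bijection of $Y_{I'}$.

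If $l(w')=l(w)$, then $\T_{y_2}\T_{y_1}\in\T_{w'}B_{I'}$, and we are done. Otherwise $T_{y_2}T_{y_1}$ is a combination of elements $T_z$ with $l(z)<l(w)$. By (\ref{eq:Mackey}), $\T_{y_2}\T_{y_1}$ then lies in
$$\sum_{z\in N_{I'},\ l(z)<l(w)}\T_z\,\C B_{I'}+\E^0_{I'}.$$
The first summands contribute zero by induction. The last one acts by zero on the restriction of every simple occurring in $x$.
\end{proof}

\section{Proofs of main results}\label{S_proofs}
\subsection{Comparison of lattices}
We return to the group $G$. Let $\X$ be a test set for the datum of \ref{SSS_datum_G}, and let $U_G(\X)$ be the corresponding lattice. For a cuspidal pair $(J,\lambda)$, set
$$\X_\lambda:=\{(I\setminus J,E')\ :\ I\supset J,\ (I,(J,\lambda,E'))\in\X\}.$$
By (G1) and (\ref{eq:alpha}), this is a test set for $\OCat_c(W_\lambda)$. Set $U_\OCat(\X):=\bigoplus_{(J,\lambda)}U(\X_\lambda)\subset\Z^\Lambda$.

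\begin{Prop}\label{Prop:compare}
\begin{enumerate}
\item An element $x$ lies in $U_G(\X)$ if and only if $\Zf_{I,w,E'}(x^\lambda;\bar v)=1$ for all $(J,\lambda)$, all $(I,E')\in\X_\lambda$, and all $w\in N_I\subset W_\lambda$ fixing $E'$.
\item $U_\OCat(\X)\subset U_G(\X)$.
\item If $\ell$ does not divide $|W|$, then $U_\OCat(\X)=U_G(\X)$.
\end{enumerate}
\end{Prop}
\begin{proof}
Part (1) follows from Proposition \ref{Prop:crit} and Lemma \ref{Lem:generic}(2).

Since $\bar v$ has order $2d$, there is a homomorphism $\Z[\zeta]\to k$ with $\zeta\mapsto\bar v$. Let $x\in U_\OCat(\X)$. By Proposition \ref{Prop:crit} and Lemma \ref{Lem:generic}(1), we have $\Zf_{I,w,E'}(x^\lambda;\zeta)=1$ for all the indices in (1). After clearing denominators, this is an equality of two monic polynomials over $\Z[\zeta]$. It specializes to $\Zf_{I,w,E'}(x^\lambda;\bar v)=1$. This proves (2).

Let us prove (3). Let $x\in U_G(\X)$, let $(I,E')\in\X_\lambda$, and let $w\in N_I$ be a tame element of $W_\lambda$ fixing $E'$. Set $r=2|W_\lambda|$. Since $\varphi^r=1$, the eigenvalues of $t_E^r$ are powers of $v$. So all zeros and poles of $\Zf_{I,w,E'}(x^\lambda;\zeta)$ are roots of unity of order dividing $2dr$.

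The number $2dr$ is prime to $\ell$, because $\ell$ is odd, $d$ divides $\ell-1$, and $W_\lambda\subset W$. Therefore these roots of unity remain distinct in $k$. By (1) we have $\Zf_{I,w,E'}(x^\lambda;\bar v)=1$, and hence $\Zf_{I,w,E'}(x^\lambda;\zeta)=1$. Now Lemma \ref{Lem:generic}(1) and Proposition \ref{Prop:crit_tame} give $x^\lambda\in U(\X_\lambda)$.
\end{proof}

\subsection{From lattices to labels}
For a subgroup $U\subset\Z^\Lambda$, let $\operatorname{lead}(U)$ be the set of $\rho\in\Lambda$ such that $U$ contains an element of $\rho+\sum_{\alpha(\rho_1)<\alpha(\rho)}\Z\rho_1$. Suppose that $(b_\rho)$ is a basis of $\Z^\Lambda$ with $b_\rho\in\rho+\sum_{\alpha(\rho_1)<\alpha(\rho)}\Z\rho_1$. Looking at the terms with the largest value of $\alpha$, we see that for $\Sigma\subset\Lambda$
$$\operatorname{lead}\big(\operatorname{Span}_\Z\{b_\rho:\rho\in\Sigma\}\big)=\Sigma.$$
By (G3), (\ref{eq:triang_O}) and (\ref{eq:alpha}), this applies both to the basis $[D_\rho]$ and to the basis $[L_c(E)]$.

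On either side, a simple module belongs to the spanning set of $U(\X)$ if and only if its cuspidal support does not lie in $\X$. Indeed, suppose that $D_\sigma$ occurs in its restriction to $I$, with $(I,\sigma)\in\X$. Then either $(I,\sigma)$ is its cuspidal support, or the cuspidal support involves a smaller set and so lies in $\X$. Therefore
\begin{equation}\label{eq:lead}
\begin{split}
\operatorname{lead}U_G(\X)&=\{\rho:\text{the cuspidal support of }D_\rho\text{ is not in }\X\},\\
\operatorname{lead}U_\OCat(\X)&=\{(J,\lambda,E):\text{the cuspidal support of }L_c(E)\text{ is not in }\X_\lambda\}.
\end{split}
\end{equation}

Order the conjugacy classes of pairs $(I,\sigma)$ first by increasing $|I|$, then by decreasing $\alpha(\sigma)$, and break ties arbitrarily. The unions of the initial segments form a chain of test sets $\varnothing=\X^0\subset\X^1\subset\dots$, where $\X^j\setminus\X^{j-1}$ is a single class.

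\begin{proof}[Proof of Theorem \ref{Thm:main}]
By (\ref{eq:lead}), the cuspidal support of $D_\rho$ is $\X^j\setminus\X^{j-1}$ exactly when $\rho$ lies in $\operatorname{lead}U_G(\X^{j-1})$ but not in $\operatorname{lead}U_G(\X^j)$. The same is true for $L_c(E)$ and $U_\OCat$. So (1) follows from Proposition \ref{Prop:compare}(3). For (2), apply that proposition to the test set of all pairs with $I\neq S$.
\end{proof}

Corollary \ref{Cor:classical} follows. Indeed, the parameter $c$ on the transpositions of $B_m$ is $-a/d$, and its denominator is $e$. A factor $\mathfrak{S}_j$ of a parabolic subgroup of $W_\lambda$ corresponds to a factor $\GL_j(q^a)$ of the Levi subgroup.

\begin{proof}[Proof of Theorem \ref{Thm:all}]
By Proposition \ref{Prop:compare}(1), $U_G(\X)$ is the direct sum of its components in the ordinary series. The component for $(J,\lambda)$ is determined by $W_\lambda$, $(n_s)$, $\X_\lambda$ and $\bar v$. So passing from $\X^{j-1}$ to $\X^j$ changes only the component of the series containing the new class. Together with (\ref{eq:lead}), this gives (1). For (2), apply Proposition \ref{Prop:compare}(2) and (\ref{eq:lead}) to the test sets $\{(I,\sigma):|I|<m\}$ for all $m$.
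\end{proof}

\subsection{Types $B$ and $C$ in small characteristic}
\begin{proof}[Proof of Theorem \ref{Thm:BC}]
Assumption (A) holds. Let $\X$ consist of all pairs with $I\neq S$. By Proposition \ref{Prop:compare}(2) and (\ref{eq:lead}), it is enough to show that $U_G(\X)\subset U_\OCat(\X)$.

Let $x\in U_G(\X)$, and fix $(J,\lambda)$. The group $W_\lambda$ has type $B_m$, with weights $(n_0,1,\dots,1)$, where $n_0$ is odd. We may assume that $m>0$. We use Proposition \ref{Prop:compare}(1) for two kinds of elements $w$.

First take $w=1$. Then $t_E=1$, so the virtual representation $x^\lambda$ restricts to zero on every proper parabolic subgroup.

Next take $I$ of type $B_{m-1}$, and let $w$ be the nontrivial element of $N_I$. It centralizes $W_I$, we can take $\varphi=1$, and $T_w$ is a Jucys--Murphy element. Let $\mu$ be obtained from $\mu'$ by adding a box of content $\gamma$. Then $t_\mu$ is the scalar $v^{n_0+2\gamma}$ if the box is in the first component, and $-v^{-n_0+2\gamma}$ if it is in the second one. Since $d$ is even, these scalars specialize at $v=\bar v$ to $\bar v^{\,n_0+2i}$, where $i\in\Z/d\Z$ is the residue of the box:
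$$i=\gamma,\qquad\text{respectively}\qquad i=\gamma-n_0+d/2.$$
Distinct residues give distinct values in $k$. So the equations $\Zf_{I,w,\mu'}(x^\lambda;\bar v)=1$ say that $x^\lambda$ is killed by each Chevalley operator $e_i$ of $\hat{\mathfrak{sl}}_d$, which removes boxes of residue $i$.

Shan and Vasserot \cite[Sections 5 and 6]{SV} showed that the classes of the finite dimensional simples in $\OCat_c(B_m)$ span the common kernel of the $e_i$ and of the annihilation operators of the Heisenberg algebra (for $d=2$ see \cite[4.2.3]{Lo}). The annihilation operators factor through restriction to the subgroups $B_{m-dj}\times\mathfrak{S}_{dj}$ with $j>0$, so they kill $x^\lambda$. As $U(\X_\lambda)$ is saturated, we get $x^\lambda\in U(\X_\lambda)$.
\end{proof}

\subsection{An example}
Let $G=\operatorname{Sp}_4(q)$ with $q$ odd, and let $\ell$ be an odd prime dividing $q+1$. There are two ordinary series: the cuspidal character $\theta_{10}$, and the principal series, for which $W_\lambda=B_2$ and $c=-1/2$.

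In $\OCat_{-1/2}(B_2)$ the simples labelled by the trivial and the reflection representations have full support. The one labelled by the sign is finite dimensional, and the remaining two have one-dimensional supports. So $G$ has exactly two cuspidal unipotent modules, labelled by $\theta_{10}$ and by the Steinberg character. Each of the two maximal Levi subgroups contributes one simple module, and two simple modules lie in the principal series. This agrees with the known decomposition matrix.

\end{document}
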